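# Optimal Coding Radius for Finitary Isomorphisms of Memoryless Fields using Save-and-Transmit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two i.i.d. finite-alphabet fields on $\mathbb Z^d$ with equal entropy can be recoded into each other by an invertible, shift-invariant code that reads each output letter from a finite window of the input. We determine how large this window has to be. For every $d\ge1$ and every pair of marginals with equal entropy, we construct a code whose window has radius greater than $r$ with probability $O(r^{-d/2})$, in both directions. If the varentropies differ, every code has probability $\Omega(r^{-d/2})$. The exponent $d/2$ was known to be attainable for general marginals only when $d=1$, and then up to a factor $r^{o(1)}$. The construction applies the save-and-transmit strategy of energy-harvesting communication to information in place of energy.

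## I. Introduction

Let $X=(X_s)_{s\in\mathbb Z^d}$ and $Y=(Y_s)_{s\in\mathbb Z^d}$ be i.i.d. fields with marginals $p$ and $q$ on finite alphabets. A *finitary isomorphism* is an invertible, shift-invariant code that turns $X$ into $Y$, such that each letter of either field can be read with certainty from a finite random window of the other. By a theorem of Keane and Smorodinsky [1], applied along each row, such a code exists whenever $H(p)=H(q)$.

The radius $R$ of the window plays the role of a blocklength, and the equality of entropies says nothing about it. A block of $n$ input letters supplies $nH$ nats on average and a block of $n$ output letters consumes the same amount, but both quantities fluctuate by order $\sqrt n$. The encoder is thus in the position of an energy-harvesting transmitter that spends at exactly its harvesting rate. This paper answers the resulting question: *how light can the tail of $R$ be?*

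### A. Main Contribution

1. For every $d$ and every pair $p,q$ of equal entropy, we construct a finitary isomorphism with
$$\Pr\{R>r\}\le Cr^{-d/2}$$
in both directions. This shows that the moment threshold $d/2$ in Gabor's invariance theorem [2] is sharp in every dimension and for every pair with unequal varentropies.

2. The bound has no logarithmic or $r^{o(1)}$ loss, so it also improves the known general result for $d=1$. When the varentropies differ, it is optimal up to the constant $C$.

3. The code is a composition of three codes, and composing finitary codes ordinarily makes the tail heavier. We avoid this loss by arranging that the letters one code has not yet produced are letters that the next code is saving anyway.

### B. Related Work

Meshalkin [3] gave an isomorphism with tail of order $r^{-1/2}$ for a particular pair of marginals on $\mathbb Z$. Parry [4] and Schmidt [5] showed that, on $\mathbb Z$, a finite mean radius in both directions forces $q$ to be a permutation of $p$. Harvey and Peres [6] proved that $\mathrm E[R^{1/2}]<\infty$ forces equal varentropies. Gabor showed that every pair of equal entropy on $\mathbb Z$ admits an isomorphism with finite moments of all orders below $1/2$ (see [2, Sec. 1]).

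On $\mathbb Z^d$, Gabor [2] proved that $\mathrm E[R^{d/2}]<\infty$ forces equal varentropies. We know of no earlier matching construction for $d\ge2$. Coding row by row cannot give one, since it is subject to the one-dimensional obstruction. With a strict entropy gap, non-invertible codes on $\mathbb Z$ can have exponential tails [7].

Save-and-transmit is due to Ozel and Ulukus [8]. Fong, Tan and Yang [9] showed by a concentration argument that a saving period of order $\sqrt{n\log n}$ absorbs the fluctuations of a block of length $n$. Here each block of $n$ sites saves order $\sqrt n$ letters. We can omit the logarithm because a block in outage gets another attempt at the next scale.

Several tools are borrowed. Nested couplings, alternation between the two directions, and the forest argument in Lemma 3 come from Keane and Smorodinsky [1], [10]. Lemma 1 is a form of coupling from the past [11]. The blocks of Lemma 2 follow Christ's construction of dyadic cubes [12]. The converse is Gabor's torus argument [2], run at a fixed ratio of scales.

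### C. Paper Outline

Section II states the results. Section III constructs the code, and Section IV proves the converse. Section V concludes. Two auxiliary lemmas are proved in the appendices.

### D. Notation

Logarithms are natural. All letters have positive probability, and each alphabet has a distinguished letter called $1$. The entropy $H(p)$ and the varentropy $\sigma_p^2$ are the mean and variance of $-\log p(X_0)$. Positive constants $C$ and $c$ may change from line to line, and they never depend on a radius or a level. We say that some data *determine* a quantity if they force its value for almost every completion of the data.

## II. Finitary Codes for Memoryless Fields

### A. Model

**Definition 1.** A *code* from $p$ to $q$ is a measurable map $\varphi$, defined almost everywhere, that commutes with the shifts of $\mathbb Z^d$ and carries $p^{\mathbb Z^d}$ to $q^{\mathbb Z^d}$.

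**Definition 2.** The *coding radius* $R_\varphi$ is the least $r$ such that the letters of $X$ on $[-r,r]^d$ determine $\varphi(X)_0$. The code is *finitary* if $R_\varphi<\infty$ almost surely. It is a *finitary isomorphism* if it is invertible and both $\varphi$ and $\varphi^{-1}$ are finitary.

### B. Main Result

**Theorem 1.** Let $d\ge1$ and $H(p)=H(q)$. There are a finitary isomorphism $\varphi$ from $p$ to $q$ and a constant $C$ such that, for all $r\ge1$,
$$\Pr\{R_\varphi>r\}\le Cr^{-d/2}\qquad\text{and}\qquad \Pr\{R_{\varphi^{-1}}>r\}\le Cr^{-d/2}.$$

**Theorem 2.** Let $H(p)=H(q)$ and $\sigma_p\ne\sigma_q$. There is $c>0$ such that every finitary code $\varphi$ from $p$ to $q$ satisfies $\Pr\{R_\varphi>r\}\ge cr^{-d/2}$ for all sufficiently large $r$.

**Remark 1.** When the varentropies differ, an isomorphism with finite $\theta$-th moments in both directions therefore exists if and only if $\theta<d/2$. When they agree, Theorem 1 still holds, but we do not claim that it is optimal. For $d=1$, lighter tails occur in the examples of [6].

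**Remark 2.** For $d\ge3$, any two marginals of equal entropy admit an isomorphism with finite mean radius in both directions. This contrasts with the rigidity in dimension one [5].

## III. Save-and-Transmit Strategy

We assume $H:=H(p)=H(q)>0$, since the other case is trivial.

### A. Prerequisites

The two fields need a common structure on which to build blocks. A *row* is a line parallel to the first coordinate axis. Let $T$ be an integer, fixed in Lemma 2, and put $\ell=10(T+1)$.

A *$p$-framing* divides each row into intervals called *frames*, according to a stationary renewal process, independently for different rows. Each frame carries a *header* of $T$ independent letters with law $p$. The frame has length $\ell$ if its first header letter is $1$, and length $\ell+1$ otherwise. Its first $T$ sites are *header sites*, and the next one is its *spare site*. A $q$-framing is defined in the same way.

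In this section distances are measured in the norm
$$\|z\|=\max\{|z_1|/\ell,|z_2|,\dots,|z_d|\}.$$
This changes coding radii by a factor of at most $\ell$. We write $\Lambda_r(x)$ for the ball of radius $r$ about $x$, and $\Lambda_r=\Lambda_r(0)$.

**Lemma 1.** The following statements hold, and also hold with $p$ and $q$ exchanged.

(a) In an i.i.d. $p$-field, there is almost surely a unique division of each row into frames whose headers are the letters at their header sites. This division is a $p$-framing. Given the framing, the other letters are i.i.d. with law $p$.

(b) Let $\mathcal F$ be a $p$-framing whose non-header sites carry i.i.d. $q$-letters. Call a site *readable* if it is neither a header site nor a spare site of $\mathcal F$. There is almost surely a unique division $\mathcal G$ of each row into frames such that the frame starting at $t$ has as its header the letters at the first $T$ readable sites in $[t,\infty)$. It is a $q$-framing independent of $\mathcal F$. Given $(\mathcal F,\mathcal G)$, the $q$-letters that were not read are i.i.d. with law $q$.

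(c) Except with probability $Ce^{-cr}$, the new framing on $\Lambda_r$ is determined by data on $\Lambda_{2r}$. These data are the letters in (a), and $\mathcal F$ together with the readable letters in (b).

The next lemma supplies the blocks, and the *pools* of sites whose letters are being saved. Put $N_k=L^{kd/2}$ and $C_1=11^d$.

**Lemma 2.** There are a perfect square $L=L(d)\ge40$ and an integer $T=T(d,p,q)$ with the following property. For every positive integer $\rho$ and every sufficiently large $k_0$, a framing determines, in a shift-equivariant way, nested partitions of $\mathbb Z^d$ into *level-$k$ blocks* and decreasing sets $P_k$ of spare sites, such that:

(i) For $k\ge1$, each level-$k$ block contains $\Lambda_{L^k/4}(z)$ and lies in $\Lambda_{2L^k}(z)$, for some site $z$.

(ii) For $k<k_0$, the set $P_k$ consists of all spare sites. For $k\ge k_0$, every ball of radius $3L^k$ contains at most $C_1\rho N_k$ points of $P_k$, and every ball of radius $L^k/5$ contains at least $(C_1+1)\rho N_k$ points of $P_{k-1}$.

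(iii) Except with probability $Ce^{-ct}$, the blocks of levels at most $k$ that meet $\Lambda_{6L^k}$, and the pools of levels at most $k$ in that ball, are determined by the framing on $\Lambda_{tL^k}$.

The proofs of Lemmas 1 and 2 are in Appendices A and B. The next lemma turns saved letters into certainty. In a coupling, two values are called *partners* if they occur together with positive probability.

**Lemma 3.** Let $\pi$ be a coupling of finite random variables $U$ and $V$. Let $\xi$ be a finite random variable, independent of $U$, whose atoms have probability at most $\delta$. Put $W=(U,\xi)$. Let $\mathcal W$ be a set of values of $W$, each of probability at most $\theta$, and let $\mathcal V$ be a set of values of $V$. There are a coupling of $W$ and $V$ and a set $\mathcal K$ of values of $W$ such that:

- the pair $(U,V)$ always lies in the support of $\pi$;
- $\Pr\{W\in\mathcal K\}\le\delta+\theta|\mathcal V|$;
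- each $w\in\mathcal W\setminus\mathcal K$ has either exactly one partner or no partner in $\mathcal V$.

*Proof.* Divide $[0,1)$ into intervals whose lengths are the probabilities of the values of $\xi$. Given $U=u$, draw a uniform point and let $\xi$ be the value whose interval contains it. If the point is below $\pi(V\in\mathcal V\mid U=u)$, draw $V$ from $\pi(\cdot\mid u,V\in\mathcal V)$. Otherwise draw it from $\pi(\cdot\mid u,V\notin\mathcal V)$.

For each $u$, at most one interval straddles the threshold. Put the corresponding values of $W$ in $\mathcal K$. Their total probability is at most $\delta$. Values whose intervals lie above the threshold have no partner in $\mathcal V$.

Let $\mathcal W_1$ be the set of values in $\mathcal W$ whose intervals lie below the threshold. Consider the restriction of the coupling to $\mathcal W_1\times\mathcal V$. Replace it by an extreme point of the polytope of nonnegative measures that have the same marginals and no larger support. The support of an extreme point is a forest, because mass could be shifted in both directions around a cycle.

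Root each tree in $\mathcal V$. Each $w\in\mathcal W_1$ with two or more partners has a child in $\mathcal V$, and distinct $w$ have distinct children. Hence there are at most $|\mathcal V|$ such $w$. Add them to $\mathcal K$. ∎

**Lemma 4.** Let $(\zeta_s)$ be independent centered random variables bounded by $b$. Let $J$ be a finite set of levels, and let $V_k$, $k\in J$, be index sets with $|V_k|\le aN_k^2$. Then
$$\Pr\Big\{\Big|\sum_{s\in V_k}\zeta_s\Big|>\tau N_k\ \text{ for all }k\in J\Big\}\le\big(2e^{-\tau^2/(6ab^2)}\big)^{|J|}.$$

*Proof.* On this event, for one of the $2^{|J|}$ choices of signs, $\sum_{k\in J}\pm N_k^{-1}\sum_{s\in V_k}\zeta_s$ exceeds $\tau|J|$. Write this sum as $\sum_sw_s\zeta_s$. Since $N_{k+1}\ge2N_k$,
$$\sum_sw_s^2\le\sum_{k,k'\in J}\frac{|V_k\cap V_{k'}|}{N_kN_{k'}}\le3a|J|.$$
Hoeffding's inequality [13] gives the claim. ∎

### B. Proof of Theorem 1

After $L$ and $T$, we choose three more parameters in the following order: a large number $\tau$, an integer $\rho$ with $\rho H\ge2\tau+1$, and a large even $k_0$.

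**Reduction to Three Conversions**

Let $\mathcal F$ denote a $p$-framing and $\mathcal G$ a $q$-framing. We use four systems, each consisting of a framing and i.i.d. letters at its non-header sites.

| System | Framing | Law of the other letters |
|---|---|---|
| $X^0$ | $\mathcal F$ | $p$ |
| $X^1$ | $\mathcal F$ | $q$ |
| $X^2$ | $\mathcal G$ | $p$ |
| $X^3$ | $\mathcal G$ | $q$ |

By Lemma 1(a), we may identify $X^0$ with $X$ and $X^3$ with $Y$. By Lemma 1(b), $X^1$ is equivalent to an independent pair $(\mathcal F,\mathcal G)$ together with i.i.d. $q$-letters on a set $S_1$. Here $S_1$ consists of the sites that are neither header sites of $\mathcal F$ nor read by $\mathcal G$. Likewise, $X^2$ is equivalent to such a pair together with i.i.d. $p$-letters on a set $S_2$. The spare sites of $\mathcal F$ lie in $S_1$, and those of $\mathcal G$ lie in $S_2$.

We identify $S_1$ with $S_2$ as follows. In each row, take the union of the intervals $[t,t+2T]$ over all starts $t$ of frames of either framing. Each component of this union has length less than $\ell$ and contains at most one start from each framing. Both sets contain every site outside the union. Within a component, both omit exactly $T$ sites per start. We match the remaining sites of each component in order. No site moves by more than distance $1$.

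Let $P^{\mathcal F}_k$ and $P^{\mathcal G}_k$ be the pools given by Lemma 2. We construct three *conversions*. Each keeps a *base* fixed and changes the law of the letters on a set of *slots*.

| Conversion | Base | Slots | Blocks | Left pool | Right pool |
|---|---|---|---|---|---|
| $X^0\to X^1$ | $\mathcal F$ | non-header sites of $\mathcal F$ | of $\mathcal F$ | $P^{\mathcal F}$ | $P^{\mathcal F}$ |
| $X^1\to X^2$ | $(\mathcal F,\mathcal G)$ | $S_1\cong S_2$ | of $\mathcal F$ | $P^{\mathcal F}$ | $P^{\mathcal G}$ |
| $X^2\to X^3$ | $\mathcal G$ | non-header sites of $\mathcal G$ | of $\mathcal G$ | $P^{\mathcal G}$ | $P^{\mathcal G}$ |

In each conversion, given the base, there are a left field and a right field on the slots. They are i.i.d., with laws $p$ and $q$ in some order. We regard a block as a set of slots.

Let $P$ and $P'$ be any two pools of a conversion, possibly the same one. By Lemma 2(i) and (ii), every block $v$ of level $k\ge k_0$ satisfies
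$$|P'_{k-1}\cap v|\ \ge\ |P_k\cap v|+\rho N_k. \tag{1}$$
The margins between the radii in (i) and (ii) cover the displacement caused by identifying $S_1$ with $S_2$.

**Saving and Transmitting within a Block**

Fix one conversion and its base. Let $P$ be the left pool and $P'$ the right pool. A block $v$ of level $k\ge k_0$ has a *sender word* and a *receiver word*:

- If $k$ is even, the sender word is the left field on $v\setminus P_k$, and the receiver word is the right field on $v\setminus P'_{k-1}$.
- If $k$ is odd, the sender word is the right field on $v\setminus P'_k$, and the receiver word is the left field on $v\setminus P_{k-1}$.

By (1), the sender word has at least $\rho N_k$ more letters than the receiver word. A word of $n$ letters in a level-$k$ block is *typical* if its negative log-probability is within $\tau N_k$ of $nH$.

We define a coupling $\pi_v$ of the two words by induction on the level. Suppose that $k$ is even; the odd case is symmetric. Let $U$ be the left field on $v\setminus P_{k-2}$, and let $V$ be the receiver word. The product of the couplings of the children of $v$ is a coupling $\pi$ of $U$ and $V$. At level $k_0$ we take $\pi$ to be the independent coupling.

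Let $\xi$ be the left field on $v\cap(P_{k-2}\setminus P_k)$. These saved letters have not been used at any lower level, and $(U,\xi)$ is the sender word. By (1), $\xi$ has at least $\rho N_k$ letters, so its atoms have probability at most $\delta=e^{-cN_k}$.

Apply Lemma 3 with $\mathcal W$ and $\mathcal V$ the sets of typical sender and receiver words. If the two words have lengths $n_W$ and $n_V$, we may take $\theta=e^{-n_WH+\tau N_k}$, and we have $|\mathcal V|\le e^{n_VH+\tau N_k}$. Therefore
$$\theta|\mathcal V|\le e^{-(\rho H-2\tau)N_k}\le e^{-N_k}.$$

Let $\pi_v$ be the resulting coupling. It depends only on the slots, blocks and pools of levels at most $k$ inside $v$. We fix one choice for each translation class of these finite data.

We say that $v$ has an *accident* if its sender word lies in $\mathcal K$. This has probability at most $2e^{-cN_k}$. We say that $v$ is in *outage* if its sender word has more than one partner under $\pi_v$.

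Let $\mathcal S$ be the set of pairs of left and right fields whose words lie in the support of $\pi_v$ for every block $v$ of level at least $k_0$. For pairs in $\mathcal S$ we have two facts:

- If $v$ is not in outage, its sender word determines its receiver word.
- If $v$ is in outage, then it has an accident or one of its two words is atypical.

The set $\mathcal S$ supports a coupling of the two fields. Indeed, take the product of $\pi_v$ over the blocks of level $k$, and fill in all remaining letters independently. This coupling has the correct marginals and satisfies the constraints of all levels up to $k$. Each constraint involves finitely many letters, so any subsequential weak limit as $k\to\infty$ is supported on $\mathcal S$.

**Calculating the Probability of Outage**

Consider any coupling supported on $\mathcal S$. Call level $k$ *bad at $x$* if some level-$k$ block that meets $\Lambda_{L^k}(x)$ is in outage, and *good* otherwise. The number of such blocks is at most a constant $C_2=C_2(d)$, by Lemma 2(i).

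Let $I$ be a finite interval of levels, all at least $k_0$. The probability of an accident in one of these blocks, at some level in $I$, is at most $Ce^{-cN_{\min I}}$.

Suppose that there is no such accident and that at least $|I|/20$ levels in $I$ are bad at $x$. Then one of the two fields has an atypical word at each of at least $|I|/40$ levels. There are at most $2(2C_2)^{|I|}$ ways to choose the field, these levels, and one block at each level.

For each choice, apply Lemma 4 to the centered negative log-probabilities of the letters of that field. Only the marginal law of the field is involved. The constants $a$ and $b$ depend on $d,\ell,p,q$, but not on $\rho$ or $k_0$. We can therefore fix $\tau$ so large that
$$\Pr\{\text{at least }|I|/20\text{ levels in }I\text{ are bad at }x\}\le Ce^{-cN_{\min I}}+2L^{-10d|I|}. \tag{2}$$
This bound is uniform in the base.

**Passing to an Isomorphism**

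By Lemma 2(ii) and stationarity, a given site belongs to a level-$k$ pool with probability $O(1/N_k)$. So almost surely every slot eventually leaves both pools.

Apply (2) with $I=[j,2j]$ and use the Borel–Cantelli lemma. Almost surely, every slot has infinitely many good even levels and infinitely many good odd levels. Each right letter can therefore be read from the left field using some $\pi_v$, and each left letter can be read from the right field.

These reading rules are measurable and shift-equivariant. For almost every base, a coupling with the correct marginals is carried by the graphs of both rules. The rules are thus mutually inverse and measure-preserving, so each conversion is an isomorphism that fixes its base.

Let $\varphi$ be the composition of the three conversions. All four systems now live on one probability space, and (2) holds for each conversion.

**Recovering Both Framings from the Input**

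Let $r$ be large, and define $K$ by $L^K\le r<L^{K+1}$. Let $\Omega_r$ be the event that $X$ on $\Lambda_{8r}$ determines both $\mathcal F$ and $\mathcal G$ on $\Lambda_r$. We claim that
$$\Pr\{\Omega_r^c\}\le Cr^{-d}. \tag{3}$$

By Lemma 1(c), $X$ on $\Lambda_{8r}$ determines $\mathcal F$ on $\Lambda_{4r}$, except with probability $Ce^{-cr}$.

Fix $x\in\Lambda_{2r}$ and consider the first conversion. By (2), some even level in $[K/4,K/2]$ is good at $x$, except with probability $Cr^{-2d}$. By Lemma 2(iii), the blocks and pools needed at these levels are determined by $\mathcal F$ on $\Lambda_r(x)$, except with probability $Ce^{-c\sqrt r}$. If $x$ is readable, it lies in no pool of $\mathcal F$. On the preceding events, its letter in $X^1$ is therefore determined.

A union bound over $x$ shows that all readable letters of $X^1$ on $\Lambda_{2r}$ are determined, except with probability $Cr^{-d}$. A second application of Lemma 1(c) proves (3).

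**Calculating the Tail of the Coding Radius**

Suppose that $k\ge k_0+4$ is even and that levels $k$, $k-2$ and $k-4$ are good at $0$ for all three conversions. Suppose also that we know $X$ on $\Lambda_{5L^k}$, and that we know both framings with their blocks and pools up to level $k$ on $\Lambda_{6L^k}$. We then decode in three steps.

1. The first conversion at level $k$ gives $X^1$ on $\Lambda_{L^k}\setminus P^{\mathcal F}_{k-1}$.
2. The second conversion at level $k-2$ needs $X^1$ only outside $P^{\mathcal F}_{k-2}$, and this pool contains $P^{\mathcal F}_{k-1}$. It gives $X^2$ on $\Lambda_{L^{k-2}-1}\setminus P^{\mathcal G}_{k-3}$.
3. The third conversion at level $k-4$ needs $X^2$ only outside $P^{\mathcal G}_{k-4}$, and this pool contains $P^{\mathcal G}_{k-3}$. It gives $Y$ on $\Lambda_{L^{k-4}}\setminus P^{\mathcal G}_{k-5}$.

Letters that belong to headers are known from the framings. A level-$i$ block that meets $\Lambda_{L^i}$ lies in $\Lambda_{5L^i}$, so each step stays within the region supplied by the previous one. The composition has thus cost only a fixed number of levels.

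Let $R(x)$ be the coding radius of $\varphi$ at $x$ in the norm $\|\cdot\|$. Let $j(x)$ be the least $j\ge k_0$ with $x\notin P_j^{\mathcal G}$. Fix $j$ with $m:=K-j\ge250$, and let $I$ be the set of levels in $[j+m/4,\,j+m/2]$. Then $|I|\ge60$. Let $E_j$ be the event that the following all hold:

- $\Omega_r$ occurs.
- In each conversion, fewer than $|I|/20$ levels in $I$ are bad at $0$.
- The blocks and pools of both framings in Lemma 2(iii), with $k=\max I$, are determined by the framings on $\Lambda_r$.

By (2), (3) and Lemma 2(iii),
$$\Pr\{E_j^c\}\le Cr^{-d}+Ce^{-cL^{md/8}}+CL^{-2dm}+Ce^{-cL^{m/2}}\le CL^{-dm}. \tag{4}$$

On $E_j$, fewer than $3|I|/20\le\lfloor|I|/6\rfloor$ levels in $I$ are bad for some conversion. Hence $I$ contains six consecutive levels that are good for all three. The three decoding steps then apply with some even $k$ satisfying $k-5\ge j$. It follows that $R(x)\le9r$ for every $x\in\Lambda_{L^j}$ with $j(x)=j$.

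By Lemma 2(ii), the fraction of sites $x\in\Lambda_{L^j}$ with $j(x)=j$ is at most $C/N_j$. This bound is deterministic, so no independence between the pools and the outages is needed. Averaging over $x\in\Lambda_{L^j}$ and using stationarity gives
$$\Pr\{R(0)>9r,\ j(0)=j\}\le\frac{C}{N_j}\Pr\{E_j^c\}\le CL^{-Kd/2}L^{-(K-j)d/2}.$$
We also have $\Pr\{j(0)>K-250\}\le C/N_K$. Summing over $j$,
$$\Pr\{R(0)>9r\}\le CL^{-Kd/2}\le Cr^{-d/2}.$$

For $\varphi^{-1}$, we first recover $\mathcal G$ from $Y$. We then recover $\mathcal F$ from the readable letters of $X^2$, using odd levels of the third conversion. This gives the analogue of (3). Finally, we run the third, second and first conversions backwards at odd levels $k$, $k-2$ and $k-4$. The pool inclusions and the estimate (4) are the same, with $P^{\mathcal F}$ as the final pool. This proves Theorem 1. ∎

## IV. Converse

We prove Theorem 2, using the usual cubes $[-r,r]^d$. Fix a large even integer $M$, and put $N=Mr$ and $\delta=\Pr\{R_\varphi>r\}$. The constants $C$ below do not depend on $M$ or $\varphi$.

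Let $\hat X$ be i.i.d. with law $p$ on the torus $(\mathbb Z/N\mathbb Z)^d$, extended periodically to $\mathbb Z^d$. If the letters on $u+[-r,r]^d$ determine an output letter of $\varphi$ at $u$, call it $\hat Y_u$. Otherwise put $\hat Y_u=*$, which happens with probability $\delta$.

The cylinder specified by $\hat X$ on $[1,mN]^d$ is mapped, up to a null set, into the cylinder specified by the letters $\hat Y_u\ne*$ on $[N+1,(m-1)N]^d$. Comparing probabilities and letting $m\to\infty$ gives the inequality of [2],
$$\prod_up(\hat X_u)\le\prod_{u:\hat Y_u\ne*}q(\hat Y_u), \tag{5}$$
where the products run over the torus. Define
$$A=\sum_u\big(-\log p(\hat X_u)-H\big),\qquad B=\sum_{u:\hat Y_u\ne*}\big(-\log q(\hat Y_u)-H\big).$$
By (5), $A-B\ge-H\,|\{u:\hat Y_u=*\}|$. Moreover, $\mathrm E[A]=0$ and $|\mathrm E[B]|\le C\delta N^d$. Hence
$$\mathrm E|A-B|\le C\delta N^d. \tag{6}$$

Suppose that $D$ lies in a cube of side at most $N-2r$. Its $r$-neighborhood contains no repeated site of the torus. The contribution of $D$ to $B$ can therefore be coupled to the i.i.d. sum $\sum_{u\in D}(-\log q(Y_u)-H)$ with $L^1$ error at most $C\delta|D|$.

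Split the torus into one cube of side $N-2r$ and a remainder of at most $2dN^d/M$ sites. Divide the remainder among $2^d$ cubes of side $N/2$. Apply the central limit theorem to the large cube and a variance bound to the other pieces. As $r\to\infty$,
$$\Big|\mathrm E|B|-\sigma_q\sqrt{2/\pi}\,N^{d/2}\Big|\le\big(CM^{-1/2}+o(1)\big)N^{d/2}+C\delta N^d.$$
Similarly, $\mathrm E|A|=(\sigma_p\sqrt{2/\pi}+o(1))N^{d/2}$. Combining these estimates with (6),
$$C\delta N^{d/2}\ge\sqrt{2/\pi}\,|\sigma_p-\sigma_q|-CM^{-1/2}-o(1).$$
For $M$ large enough, the right side is bounded below by a positive constant for all large $r$. Thus $\delta\ge cr^{-d/2}$. ∎

## V. Conclusion and Future Work

For memoryless fields on $\mathbb Z^d$ with equal entropy and unequal varentropy, the optimal tail of the coding radius has order exactly $r^{-d/2}$. This order is the density of letters that must be saved to absorb the fluctuations in a block of radius $r$. We have not determined the best constant. It would also be natural to extend the construction to Markov sources and to other groups of polynomial growth.

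## Appendix A: Proof of Lemma 1

We start with (b). Call a stretch of $\ell+3$ consecutive frames of $\mathcal F$ *synchronizing* if two conditions hold. All its frames have length $\ell$. Its readable letters equal $1$ at the last site of each frame and differ from $1$ elsewhere.

Within such a stretch, a new frame that starts at the last site of an $\mathcal F$-frame has length $\ell$. A new frame that starts at any other site has length $\ell+1$. The offset of the start within the $\mathcal F$-frames therefore increases by one at each step until it reaches the last site, and then stays there. So all sequences of frames that enter the stretch leave it through the same start.

Disjoint groups of $\ell+3$ frames are synchronizing independently, with a fixed positive probability. This gives existence and uniqueness of $\mathcal G$. It also gives (c), after a union bound over the $O(r^{d-1})$ rows that meet $\Lambda_r$.

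Now condition on $\mathcal F$. A frame starting at $t$ reads only sites in $[t,t+2T]$, and $2T<\ell$. Whether $t$ is a start thus depends only on letters before $t$, and the header read at $t$ consists of fresh letters. The frames of $\mathcal G$ consequently evolve as a renewal process with i.i.d. headers.

Since $\ell$ and $\ell+1$ are coprime, the corresponding finite Markov chain is irreducible and aperiodic. Its only two-sided law is the stationary one, which does not depend on $\mathcal F$. Finally, whether a site is read depends only on earlier letters, and unread letters have no influence on $\mathcal G$. The unread letters therefore remain i.i.d. given $(\mathcal F,\mathcal G)$.

For (a), use the same argument with every site readable. A synchronizing stretch now consists of $\ell+3$ consecutive intervals of length $\ell$, with the same pattern of letters. ∎

## Appendix B: Proof of Lemma 2

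Put $\Delta=(2L+1)^d$ and $Q=8\Delta$. Choose $T_0$ so that every word of length $T_0$ has probability at most $1/Q$ under both $p$ and $q$, and set $T=1+2T_0$. After its first letter, each header consists of two *labels* of length $T_0$. The labels are independent of the positions of the frames. Fix a total order on labels.

**Blocks.** The level-$0$ blocks are the frames. The center of a frame is its first site, and the frame uses its first label.

Suppose that the level-$(k-1)$ centers are $L^{k-1}$-separated and carry conditionally i.i.d. labels. Join two centers when their distance is less than $L^k$. Each has at most $\Delta$ neighbors. Order the centers by label, breaking ties lexicographically in $\mathbb Z^d$. Declare a center to be a level-$k$ center if none of its smaller neighbors is one.

To see that this rule is well defined, group the label values into at most $Q+1$ consecutive bins, each of probability at most $2/Q$. Then $n$ independent labels are nonincreasing with probability at most $2^{n+Q}(2/Q)^n$. A decreasing path of $n$ centers therefore starts at a given center with probability at most
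$$\Delta^n2^{n+Q}(2/Q)^n=2^{Q-n}. \tag{7}$$
In particular, there are almost surely no infinite decreasing paths.

The level-$k$ centers are $L^k$-separated, and every level-$(k-1)$ center is within distance $L^k$ of one of them. Attach each level-$(k-1)$ block to the level-$k$ center nearest to its own center, breaking ties lexicographically. This defines the level-$k$ blocks.

Each block lies within distance $1+\sum_{i=1}^kL^i\le2L^k$ of its center $z$. If a site is within distance $L^k/4$ of $z$, then its level-$(k-1)$ center is within distance $L^k/4+2L^{k-1}<L^k/2$ of $z$, and so is attached to $z$. This proves (i). It also shows that each block has at least two children.

Give each new block the second label of the frame at the center of its lexicographically first child not containing $z$. That site is never a center again, so no label is used twice. The new labels are thus i.i.d. given the construction so far.

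**Pools.** For $k<k_0$, let $P_k$ be the set of all spare sites. For $k\ge k_0$, form $P_k$ by keeping the lexicographically first $\rho N_k$ points of $P_{k-1}$ in each level-$k$ block. A ball of radius $3L^k$ meets at most $11^d$ such blocks, which gives the upper bound in (ii).

A ball of radius $L^k/5$ contains at least $c_dL^d$ whole blocks of level $k-1$, where $c_d>0$ depends only on $d$. For $k>k_0$, it therefore contains at least $c_dL^{d/2}\rho N_k$ points of $P_{k-1}$. Choose $L$ so that $c_dL^{d/2}\ge C_1+1$. For $k=k_0$, the ball contains at least a constant multiple of $N_k^2$ spare sites, which is enough when $k_0$ is large. This proves the lower bound in (ii). By induction, it also shows that each block has enough points from which to form $P_k$.

**Locality.** It suffices to treat large $t$. For $1\le j\le k$, put $n_j=\lfloor t2^{k-j}/10\rfloor$. By (7), the probability that at some level $j\le k$ a decreasing path of $n_j$ centers starts in $\Lambda_{tL^k}$ is at most
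$$\sum_{j=1}^k(2tL^{k-j+1}+1)^d\,2^{Q-n_j}\le Ce^{-ct}.$$
Outside this event, the level-$j$ blocks, labels and pools at a site are determined by the level-$(j-1)$ data within distance $(n_j+C)L^j$. The total distance needed from the origin is at most
$$6L^k+\sum_{j=1}^k(n_j+C)L^j\le tL^k.$$
This proves (iii). ∎

## References

[1] M. Keane and M. Smorodinsky, "Bernoulli schemes of the same entropy are finitarily isomorphic," *Ann. of Math.*, vol. 109, pp. 397–406, 1979.

[2] U. Gabor, "Moments of finitary factor maps between Bernoulli processes," arXiv:2509.06018, 2025.

[3] L. D. Meshalkin, "A case of isomorphism of Bernoulli schemes," *Dokl. Akad. Nauk SSSR*, vol. 128, pp. 41–44, 1959.

[4] W. Parry, "Finitary isomorphisms with finite expected code lengths," *Bull. London Math. Soc.*, vol. 11, pp. 170–176, 1979.

[5] K. Schmidt, "Invariants for finitary isomorphisms with finite expected code lengths," *Invent. Math.*, vol. 76, pp. 33–40, 1984.

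[6] N. Harvey and Y. Peres, "An invariant of finitary codes with finite expected square root coding length," *Ergodic Theory Dynam. Systems*, vol. 31, 2011. arXiv:math/0309120.

[7] N. Harvey, A. E. Holroyd, Y. Peres and D. Romik, "Universal finitary codes with exponential tails," *Proc. London Math. Soc.*, vol. 94, 2007. arXiv:math/0502484.

[8] O. Ozel and S. Ulukus, "Achieving AWGN capacity under stochastic energy harvesting," *IEEE Trans. Inf. Theory*, vol. 58, no. 10, pp. 6471–6483, 2012.

[9] S. L. Fong, V. Y. F. Tan and J. Yang, "Non-asymptotic achievable rates for energy-harvesting channels using save-and-transmit," arXiv:1507.02444, 2015.

[10] M. Keane and M. Smorodinsky, "A class of finitary codes," *Israel J. Math.*, vol. 26, pp. 352–371, 1977.

[11] J. G. Propp and D. B. Wilson, "Exact sampling with coupled Markov chains and applications to statistical mechanics," *Random Structures Algorithms*, vol. 9, pp. 223–252, 1996.

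[12] M. Christ, "A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral," *Colloq. Math.*, vol. 60/61, pp. 601–628, 1990.

[13] W. Hoeffding, "Probability inequalities for sums of bounded random variables," *J. Amer. Statist. Assoc.*, vol. 58, pp. 13–30, 1963.
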